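\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}

\title{Incidence estimates for rigid motions and sums of rotated sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kakeya estimate for the flats of rigid motions in the Elekes--Sharir framework, in every dimension and without assuming that the flats are well spaced. As a consequence, if $A,B\subset\RR^d$ are nonempty Borel sets, then $A+\theta B$ has Hausdorff dimension at least $\min(\dim A+\dim B,d)$ for almost every $\theta\in O(d)$. This settles the dimension form of Mattila's rotation problem.
\end{abstract}

\maketitle

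\section{Introduction}

Elekes and Sharir \cite{ES} showed that questions about distances can be turned into incidence problems in the group of rigid motions. The motions taking a point $x$ to a point $y$ form a flat, and a motion that carries many points of one set into another lies on many of these flats. For subsets of the plane the flats are lines in $\RR^3$, and Guth and Katz \cite{GK} solved the resulting problem. When points are replaced by $\delta$-balls, the lines become tubes and one runs into the Kakeya problem. Guth, Solomon, and Wang \cite{GSW} found the analogue of the Guth--Katz theorem for tubes that are spread out as evenly as possible, and they deduced a discretized form of Falconer's conjecture for well spaced planar sets. Here we allow any spacing compatible with a given dimension, and we work in $\RR^d$ for every $d\ge2$. We find the level of richness above which rich motions are rare.

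Write a rigid motion as $g(x)=\theta x+z$ with $\theta\in O(d)$ and $z\in\RR^d$. Given $\delta$-separated sets $E_1,E_2\subset[0,1]^d$, call $g$ \emph{$r$-rich} if $|g(x)-y|\le\delta$ for at least $r$ pairs $(x,y)\in E_1\times E_2$. Let $P_r$ be the set of $r$-rich motions and $|P_r|$ its Haar measure. Chebyshev's inequality gives
\begin{equation}\label{trivial}
|P_r|\lesssim r^{-1}\delta^d|E_1||E_2|.
\end{equation}
For the tubes that come from $N$ well spaced points in the plane, \cite{GSW} bounds the number of $r$-rich $\delta$-balls by $\delta^{-\eps}r^{-2}N^3$ once $r>\max(\delta^{2-\eps}N^2,1)$. This bound does not survive when the spacing is relaxed. Take a $\delta$-net in a ladder with $\delta^{-1/2}$ rungs, each of length $\delta^{1/2}$, placed $\delta^{1/2}$ apart. This is the train track of \cite{KT,GIOW}. It has $N\sim\delta^{-1}$ points, and there are $\gtrsim N^{3/2}$ different $\delta$-separated motions of richness $\sim N$. Our first theorem says that the threshold on $r$ does survive.

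\begin{theorem}\label{rich}
For every $d\ge2$ and $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Suppose that each ball of radius $R\ge\delta$ contains $\lesssim(R/\delta)^{s_i}$ points of $E_i$, where $0\le s_i\le d$. If
$$r\ge\delta^{-\eps}\max(\delta^{d-s_1-s_2},1),$$
then
$$|P_r|\le\delta^{\eta}\,r^{-1}\delta^d|E_1||E_2|.$$
\end{theorem}

The threshold is sharp up to the factor $\delta^{-\eps}$, since for random sets \eqref{trivial} is attained at $r\sim\max(\delta^{d-s_1-s_2},1)$.

The continuous version of this question goes back to the 1980s. Let $A,B\subset\RR^d$ have Hausdorff dimensions $s$ and $t$. The sum $A+\theta B$ should be as large as possible for almost every $\theta$: it should have dimension at least $\min(s+t,d)$, and positive measure if $s+t>d$. Kahane \cite{Ka} and Mattila \cite{M84} obtained results of this kind when $B$ is also dilated at random. With rotations alone, Mattila \cite{M85} needed one of the two dimensions to exceed $(d+1)/2$. Whether this hypothesis can be removed is Mattila's problem; see \cite[Chapter 7]{M15} and \cite{M22}. It is a companion of Falconer's problem, because the natural $L^2$ quantity in both is the Mattila integral, and that integral can diverge. The Fourier method gives the expected dimension if $t\le(d-1)/2$. Combined with the estimate of Du and Zhang \cite{DZ}, it gives $\min(s+\frac{d-1}{d}t,d)$ in general \cite{M22}. For two sets of dimension $d/2$ these bounds give $d-\frac12$.

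A proof of Falconer's conjecture has recently been announced \cite{O}, and Pham, Shen, and Tran \cite{PST} have settled Mattila's problem in the plane. We do not use either result. We prove the expected dimension bound for all $d$. To our knowledge it is new for every $d\ge3$.

\begin{theorem}\label{sums}
Let $d\ge2$, and let $A,B\subset\RR^d$ be nonempty Borel sets. For almost every $\theta\in O(d)$,
$$\dim(A+\theta B)\ge\min(\dim A+\dim B,\ d).$$
Moreover, the set of $\theta$ for which this inequality fails by more than $\eps$ has Hausdorff dimension at most $\binom d2-\eta$, where $\eta=\eta(d,\eps)>0$.
\end{theorem}

If one of the sets has equal Hausdorff and packing dimensions, then the reverse inequality holds for every $\theta$, so the theorem is sharp. We do not prove that $A+\theta B$ has positive measure when $\dim A+\dim B>d$. That half of Mattila's problem, which is the one needed for intersections, remains open for $d\ge3$. We do get positive measure for $A+\theta B+\theta'C$, for almost all $\theta$ and $\theta'$, whenever $\dim A+\dim B\ge d$ and $\dim C>0$, since \cite{M85} then applies to $A+\theta B$ and $C$.

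Both theorems come from an estimate for an arbitrary set of flats, or equivalently an arbitrary set $X$ of pairs $(x,y)$. We write $|Z|_\delta$ for the number of $\delta$-cubes of the standard grid that meet $Z$, and $N_\rho(Z)$ for the $\rho$-neighborhood of $Z$.

\begin{theorem}\label{main}
For every $d\ge2$ and $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $X\subset[0,1]^d\times[0,1]^d$ be $\delta$-separated. Suppose that
\begin{equation}\label{wolff}
|X\cap B_R\cap N_\rho(S)|\le\Lambda\,(\rho/\delta)(R/\delta)^{d-1}
\end{equation}
whenever $\delta\le\rho\le R\le1$, $B_R$ is a ball of radius $R$, and $S$ is the graph of a rigid motion. Then, for all $\theta\in O(d)$ outside a union of at most $\delta^{\eta-\binom d2}$ balls of radius $\delta$, every subset $X'\subset X$ with $|X'|\ge\delta^\eta|X|$ satisfies
$$\big|\{y-\theta x:(x,y)\in X'\}\big|_\delta\ge\delta^\eps\Lambda^{-1}|X|.$$
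\end{theorem}

Condition \eqref{wolff} plays the role of the Wolff axioms. For $d=2$ the theorem is a case of the Kakeya theorem of Wang and Zahl \cite{WZ}, which is the one deep result that we use.

The following example shows that Theorem \ref{main} is sharp, and it also guides the proof. Let $X$ be a $\delta$-net in the diagonal $\{(x,x)\}$, so that $|X|\sim\delta^{-d}$ and $\Lambda\sim\delta^{-1}$. For half of all $\theta\in O(d)$ the matrix $I-\theta$ is singular. For these $\theta$, the image of $X$ lies in a hyperplane and has covering number $\lesssim\Lambda^{-1}|X|$.

We show that a worst counterexample to the theorem would have to look like this. First we rotate only in a random $2$-plane. This gives a Kakeya problem in $\RR^3$, and so it produces planks containing too many tubes. For $d\ge3$ these planks are much too light to contradict \eqref{wolff}. But in a worst counterexample there is no room to spare, and we use this to glue the planks from different $2$-planes together. The images of $X$ turn out to be unions of essentially disjoint hyperplanes. The part of $X$ above one hyperplane lies near the graph of a single rigid motion, and it does contradict \eqref{wolff}.

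The strategy of extracting structure from a worst counterexample is familiar from \cite{KLT,WZs}. Random slices were used to lower the dimension of an incidence problem by Cs\"ornyei and Stull \cite{CS}. The uniformization in Section 2 is a standard device (cf.\ \cite{KS}), and our averaging arguments are of the kind used in Marstrand's theorem \cite{M15} and by C\'ordoba \cite{Co}.

\section{Coordinates and uniform configurations}

Fix $d\ge2$ and put $D=\binom d2$. Implicit constants may depend on $d$.

\subsection{Cayley coordinates}
Identify the skew-symmetric $d\times d$ matrices with $\RR^D$. The Cayley map $\theta(\omega)=(I-\omega)^{-1}(I+\omega)$ is a diffeomorphism from $\RR^D$ onto an open subset of $O(d)$. If $a=x+y$ and $u=y-x$, then
$$(I-\omega)\big(y-\theta(\omega)x\big)=u-\omega a.$$
From now on, a point of $X$ is written $\ell=(a,u)$, and we put
$$z=\pi_\omega(\ell)=u-\omega a.$$
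Since $a\cdot u=|y|^2-|x|^2$, the graphs of rigid motions are exactly the affine $d$-planes on which $(a-a')\cdot(u-u')=0$ for every pair of points. We call them \emph{null planes}. Translations and dilations preserve null planes. Since $a\cdot\omega a=0$, we may use $z$ in place of $u$ in their definition.

For dyadic $\delta$, let $\Omega_\delta=\delta\ZZ^D\cap[0,1)^D$. For $\beta>0$, consider the following statement.

\medskip
\noindent$K(\beta)$: \emph{There is $\eta>0$ such that the following holds for all small dyadic $\delta$. If $X\subset[0,1)^{2d}$ is $\delta$-separated and obeys \eqref{wolff} for all null planes, then there are at most $\delta^{\eta-D}$ matrices $\omega\in\Omega_\delta$ for which some $X'\subset X$ has $|X'|\ge\delta^\eta|X|$ and $|\pi_\omega(X')|_\delta<\delta^\beta\Lambda^{-1}|X|$.}
\medskip

To prove Theorem \ref{main}, it suffices to prove $K(\beta)$ for all $\beta>0$. Indeed, finitely many sets $\theta([0,1)^D)\theta_0$ cover $O(d)$, and replacing $x$ by $\theta_0x$ preserves the family of graphs. Changing coordinates, rescaling to the unit cube, and rounding $\omega$ to $\Omega_\delta$ affect $\delta$, $\Lambda$, and covering numbers only by bounded factors.

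Since \eqref{wolff} gives $|X|\lesssim\Lambda\delta^{-d}$, the statement $K(\beta)$ is trivial for $\beta>d$. Let $\sigma\in[0,d]$ be the infimum of those $\beta>0$ for which it holds. Our goal is to show that $\sigma=0$.

\subsection{Uniform configurations}
We work along a sequence $\delta\to0$ and pass to subsequences freely. We write $F\lessapprox G$ if $F\le\delta^{-o(1)}G$, uniformly in all other variables, and $F\approx G$ if also $G\lessapprox F$.

A \emph{configuration} is a finite probability space for each $\delta$. A \emph{statistic} is a function on it that takes at most $\delta^{-O(1)}$ values. A \emph{refinement} is obtained by conditioning on an event of probability $\gtrapprox1$. The configuration is \emph{uniform} for a statistic $U$ if there is a number $H(U)$ such that every value of $U$ that occurs has probability $\approx\delta^{H(U)}$.

\begin{lemma}\label{uniform}
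Given countably many statistics, there is a refinement that is uniform for all of them. If a configuration is uniform for $U$, then $H(U)$ has the same value in every refinement that is uniform for $U$.
\end{lemma}

\begin{proof}
Consider first $U_1,\dots,U_J$. Discard the outcomes at which some $U_i$ takes a value of probability less than $\delta^C$, with $C$ large. By dyadic pigeonholing, there is an event of probability $p\gtrsim(\log1/\delta)^{-J}$ on which every value of $U_i$ has original probability in $[p_i,2p_i]$. There are at most $1/p_i$ such values. Repeatedly delete from this event any fiber of any $U_i$ whose remaining part has probability less than $pp_i/(2J)$. We delete at most $p/2$ in total, and what remains is uniform for each $U_i$. Now let $J$ tend to infinity slowly as $\delta\to0$.

For the second claim, note that a refinement does not increase the number of values of $U$, and it increases the probability of each value by a factor $\lessapprox1$.
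\end{proof}

Whenever we introduce new statistics, we apply Lemma \ref{uniform} to them and to their joint values with the earlier ones, without further comment. This does not change any number already defined. Put $H(U\mid V)=H(U,V)-H(V)$. Then each value of $V$ occurs together with $\approx\delta^{-H(U\mid V)}$ values of $U$, and each of these has conditional probability $\approx\delta^{H(U\mid V)}$. The numbers $H$ are limits of Shannon entropies divided by $\log(1/\delta)$. So they obey the chain rule, and additional conditioning does not increase them. If $V$ determines $U$ up to $\lessapprox1$ possibilities, then $H(U\mid V)=0$.

For a bounded vector $v$ and $0\le w\le1$, let $[v]_w$ be the corner of the dyadic cube of side $\sim\delta^w$ containing $v$. Write $[v]=[v]_1$. Entropies involving $[v]_w$ are Lipschitz in $w$. We make configurations uniform at all rational $w$. By approximation, the resulting upper bounds for the sizes of fibers then hold at all scales simultaneously, with losses $\lessapprox1$.

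\section{Finding heavy planks}

We use the Kakeya theorem in the following form. A $\delta$-tube has radius $\delta$ and length $1$.

\begin{theorem}[{Wang--Zahl \cite[Theorem 1.2 and Corollary 1.10]{WZ}}]\label{kakeya}
For every $\eps>0$ there is $C$ such that the following holds for small $\delta$. Let $\TT$ be a set of essentially distinct $\delta$-tubes in the unit ball of $\RR^3$, and let $m\ge1$. Suppose that every box of dimensions $\rho_1\times\rho_2\times2$ contains at most $m\rho_1\rho_2\delta^{-2}$ tubes of $\TT$. If $Y(T)\subset T$ and $|Y(T)|\ge\alpha|T|$ for each $T\in\TT$, then
$$\Big|\bigcup_{T\in\TT}Y(T)\Big|\ge\delta^\eps\alpha^Cm^{-1}\sum_{T\in\TT}|T|.$$
\end{theorem}

Consider a configuration of pairs $(\ell,\omega)\in X\times\Omega_\delta$, where $X\subset[0,1)^{2d}$ is $\delta$-separated. Put
$$M=H(\ell\mid\omega,[z]).$$
Thus each fiber of $\pi_\omega$, at resolution $\delta$, contains $\approx\delta^{-M}$ points of the configuration. Adjoin an independent random $2$-plane $V$ through the origin in $\RR^d$, chosen uniformly from a maximal $\delta$-separated subset of the Grassmannian. Then $H(V\mid\ell,\omega)=2(d-2)$. We write $v_V$ and $v_{V^\perp}$ for the orthogonal projections of a vector $v$.

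\begin{prop}\label{planks}
Suppose that $H(\omega\mid\ell)=D$. After a refinement, there are numbers $0\le c\le b\le1$ and a statistic $W$ with the following properties. It is a function of $(\ell,\omega,V)$, and it determines $\omega$, $V$, and an orthonormal basis $n,e$ of $V$. Moreover,
\begin{equation}\label{heavy}
H(\ell\mid W)\ge M+(1-b)+(1-c),
\end{equation}
and any two points $\ell,\ell'$ that occur with the same value of $W$ satisfy
\begin{equation}\label{shape}
\begin{gathered}
|(z-z')_{V^\perp}|\lessapprox\delta,\qquad |(z-z')\cdot n|+|(a-a')\cdot e|\lessapprox\delta^b,\\
|(z-z')_V|+|(a-a')_V|\lessapprox\delta^c.
\end{gathered}
\end{equation}
\end{prop}

It helps to look at the exponents when $b=1$ and $c=0$. In that case, a fiber of $W$ lies near a null plane, namely one on which $a\cdot e$ and the projection of $z$ to $e^\perp$ are constant. By \eqref{heavy}, this plane carries $\delta^{-1}$ times as many points as a fiber of $\pi_\omega$. To get the right bound for $M$ from \eqref{wolff}, we need a null plane that carries $\delta^{-(d-1)}$ times as many. So this case finishes the proof when $d=2$, and it falls short by a factor $\delta^{-(d-2)}$ in general.

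\begin{proof}
Let $J$ be the matrix that rotates $V$ by a right angle and vanishes on $V^\perp$. Write $\omega=\tau J+\omega'$ with $\omega'$ orthogonal to $J$. All roundings below are taken in an orthonormal frame adapted to $V$. Put $\tilde u=u-[\omega']a$, so that
$$z=\tilde u-\tau Ja_V+O(\delta).$$
Define three statistics:
$$\Sigma=(V,[\omega'],[\tilde u_{V^\perp}]),\qquad T=([a_V],[\tilde u_V]),\qquad Q=([\tau],[z_V]).$$
We view $T$ as the $O(\delta)$-tube around the segment $\tau\mapsto(\tau,\tilde u_V-\tau Ja_V)$ in $\RR\times V\cong\RR^3$, where $\tau$ ranges over a fixed bounded interval. Then $Q$ is a $\delta$-cube in this tube.

Both $\Sigma$ and $T$ are functions of $(\ell,V,[\omega'])$, and $[\omega']$ has $\lesssim\delta^{-(D-1)}$ values for each $V$. Since $H(\omega\mid\ell,V)=D$, it follows that
\begin{equation}\label{free}
H([\tau]\mid\ell,\Sigma)=1.
\end{equation}
The statistics $(\Sigma,Q)$ and $(\omega,V,[z])$ determine each other up to $O(1)$ possibilities. Put $\kappa=H(T\mid\Sigma,Q)$. As $V$ is independent of $(\ell,\omega)$, we have
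\begin{equation}\label{split}
M=H(\ell\mid\Sigma,Q)\le\kappa+H(\ell\mid\Sigma,T).
\end{equation}

Fix a value of $\Sigma$, and let $\TT$ be the set of tubes that occur with it. By \eqref{free}, each tube occurs with $\approx\delta^{-1}$ cubes $Q$. Each cube occurs with $\approx\delta^{-\kappa}$ tubes. So the number of cubes is $\approx\delta^{\kappa-1}|\TT|$.

We now assign tubes to boxes. If $\kappa=0$, assign each tube to a box of comparable size around it. Otherwise, take $0<\eps<\kappa$ and put $m=\delta^{\eps-\kappa}$. As long as some box of cross-section $\rho_1\times\rho_2$ contains more than $m\rho_1\rho_2\delta^{-2}$ unassigned tubes, assign these tubes to that box. We claim that at least half of the tubes get assigned when $\delta$ is small. If not, apply Theorem \ref{kakeya} with $\eps/2$ to the remaining tubes, shaded by their cubes. (This requires only a fixed rescaling and passing to a constant fraction of the tubes.) We find $\gtrapprox\delta^{\eps/2}m^{-1}\delta^{-1}|\TT|=\delta^{\kappa-1-\eps/2}|\TT|$ cubes, which is too many.

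Do this for every value of $\Sigma$, and let $\eps$ tend to zero slowly. After a refinement, every tube is assigned to a box $P$, and all the boxes have cross-section $\approx\delta^b\times\delta^c$ for some $0\le c\le b\le1$. Each box originally received $\gtrapprox\delta^{-\kappa+b+c-2}$ tubes. Therefore
$$H(P\mid\Sigma)\le H(T\mid\Sigma)-\kappa-(1-b)-(1-c).$$
Since $P$ is a function of $(\Sigma,T)$, this and \eqref{split} give
$$H(\ell\mid\Sigma,P)\ge M+(1-b)+(1-c).$$
Let $W=(\omega,\Sigma,P)$. We have $H(\omega\mid\Sigma,P)\le1$, while $H(\omega\mid\ell,\Sigma,P)=1$ by \eqref{free}. So additional conditioning on $\omega$ does not lower the entropy of $\ell$, and \eqref{heavy} follows.

Finally, our segments are uniformly transverse to the planes on which $\tau$ is constant. So the sections of $P$ by these planes lie in translates of a single rectangle in $V$ with sides $\lessapprox\delta^b$ and $\lessapprox\delta^c$. Let $n$ be the direction of its short side, and let $e=Jn$. For two points assigned to $P$, the vector
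$$(\tilde u-\tilde u')_V-\tau J(a-a')_V$$
has length $\lessapprox\delta^c$ and has $n$-component $\lessapprox\delta^b$, for every $\tau$ in our interval. Taking the coefficient of $\tau$ gives the bounds on $a-a'$ in \eqref{shape}. Taking the actual value of $\tau$ gives the bounds on $(z-z')_V$. The bound on $(z-z')_{V^\perp}$ holds because $\Sigma$ is fixed.
\end{proof}

\section{Proof of Theorem \ref{main}}

Recall that $\sigma$ is the infimum of those $\beta$ for which $K(\beta)$ holds. We suppose that $\sigma>0$ and derive a contradiction.

\subsection{An extremal configuration}
For each large $j$, the statement $K(\sigma-1/j)$ fails with $\eta=1/j$ at arbitrarily small scales. So along a sequence $\delta\to0$ we obtain a set $X$ obeying \eqref{wolff}, together with $\gtrapprox\delta^{-D}$ matrices $\omega\in\Omega_\delta$ and subsets $X_\omega\subset X$, such that
$$|X_\omega|\gtrapprox|X|,\qquad|\pi_\omega(X_\omega)|_\delta\lessapprox\delta^\sigma\Lambda^{-1}|X|.$$
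Necessarily $1\le\Lambda\le|X|$, so we may assume that $\Lambda\approx\delta^{-\lambda}$ for some $\lambda$.

Choose $(\ell,\omega)$ uniformly among the pairs with $\ell\in X_\omega$. This is a refinement of the uniform distribution on $X\times\Omega_\delta$. Hence $H(\omega\mid\ell)=D$ and $\delta^{-H(\ell\mid\omega)}\approx|X|$, and so
\begin{equation}\label{Mlower}
M=H(\ell\mid\omega)-H([z]\mid\omega)\ge\lambda+\sigma.
\end{equation}
The next lemma says that no part of this configuration, viewed over a shorter range of scales, is as bad as the whole.

\begin{lemma}\label{rescale}
For $0\le c\le b\le1$,
$$H(\ell\mid\omega,[a]_c,[z]_b)\le M+(d-\sigma)(1-b)-\sigma c.$$
\end{lemma}

\begin{proof}
By \eqref{Mlower}, it is enough to bound the left side by $\lambda+d(1-b)+\sigma(b-c)$. If $b=c$, the conditioning confines $\ell$ to a ball of radius $O(\delta^b)$, and the bound follows from \eqref{wolff} with $\rho=R$.

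Suppose that $b>c$, and put $k=H(\ell\mid[\ell]_b)$. Fix a value of $[\ell]_c$, and rescale its cube to the unit cube. The values of $[\ell]_b$ in it become a $\tilde\delta$-separated set $\tilde X$, with $\tilde\delta\sim\delta^{b-c}$. Each point of $\tilde X$ stands for $\approx\delta^{-k}$ points of $X$. So $\tilde X$ obeys \eqref{wolff} at scale $\tilde\delta$, with a constant $\lessapprox\delta^{-\lambda-d(1-b)+k}$. Since $H(\omega\mid\ell)=D$, the pairs $([\ell]_b,[\omega]_{b-c})$ that occur make up a fraction $\gtrapprox1$ of $\tilde X\times\Omega_{\tilde\delta}$. By uniformity, $K(\beta)$ for all $\beta>\sigma$ now gives
$$H([\ell]_b\mid[\ell]_c,[\omega]_{b-c},\tilde z)\le\lambda+d(1-b)-k+\sigma(b-c),$$
where $\tilde z$ is the rounding of $\pi_{[\omega]_{b-c}}([\ell]_b-[\ell]_c)$ at scale $\delta^b$. The three conditioning statistics are determined by $(\omega,[a]_c,[z]_b)$ up to $O(1)$ possibilities. Passing from $[\ell]_b$ to $\ell$ adds at most $k$.
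\end{proof}

\subsection{The planks have full width and minimal thickness}
Adjoin $V$ and apply Proposition \ref{planks}. We show that $b=1$ and $c=0$. By \eqref{shape} we have $H([z]_b\mid W)\le b-c$, so \eqref{heavy} gives
\begin{equation}\label{lower}
H(\ell\mid W,[z]_b)\ge M+2(1-b).
\end{equation}
We bound the left side from above by averaging over $V$. For a fixed bounded vector $v\ne0$ and $\rho\ge\delta$, a uniformly chosen $V$ satisfies
\begin{equation}\label{grass}
\mathbb P(|v_{V^\perp}|\le\rho)\lesssim(\rho/|v|)^{d-2},\qquad\mathbb P(|v_V|\le\rho)\lesssim(\rho/|v|)^2.
\end{equation}

Fix $(\ell,\omega)$, and consider the points $\ell'$ that occurred with this $\omega$ before $V$ was adjoined. By Lemma \ref{rescale}, the number of them with $|z'-z|\lesssim\delta^w$ is $\lessapprox\delta^{-M-(d-\sigma)(1-w)}$. Sum the first bound in \eqref{grass} over the dyadic sizes of $z'-z$. The expected number of $\ell'$ with $|z'-z|\lesssim\delta^b$ and $|(z'-z)_{V^\perp}|\lessapprox\delta$ is then
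$$\lessapprox\max_{b\le w\le1}\delta^{-M-(2-\sigma)(1-w)}.$$
These points include the fiber of $(W,[z]_b)$ through $\ell$. A refinement has probability $\gtrapprox1$, so Markov's inequality and \eqref{lower} give
$$2(1-b)\le\max(2-\sigma,0)(1-b).$$
Since $\sigma>0$, we conclude that $b=1$.

Now \eqref{lower} says that $H(\ell\mid W,[z])\ge M$. By Lemma \ref{rescale}, the number of $\ell'$ with $[z']=[z]$ and $|a'-a|\lesssim\delta^w$ is $\lessapprox\delta^{-M+\sigma w}$. On a fiber of $W$ we have $|(a'-a)_V|\lessapprox\delta^c$. The same averaging, with the second bound in \eqref{grass}, gives
$$M\le M-\min_{0\le w\le c}\big(\sigma w+2(c-w)\big).$$
Hence $c=0$.

We also have $H(\ell\mid W,[z])\le M$ and $H([z]\mid W)\le1$. To summarize,
\begin{equation}\label{exact}
H(\ell\mid W)=M+1,\qquad H(\ell\mid W,[z])=M,
\end{equation}
and any two points in a fiber of $W$ satisfy
\begin{equation}\label{slab}
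\operatorname{dist}(z'-z,\RR e)\lessapprox\delta,\qquad|(a'-a)\cdot e|\lessapprox\delta.
\end{equation}

\subsection{Gluing the planks along a hyperplane}
Given $(\ell,\omega,V)$, draw two more points independently. Draw $\ell_1$ from the conditional law of $\ell$ given $(W,[z])$, and draw $\ell_2$ from the conditional law of $\ell$ given $W$. Write $\ell_i=(a_i,u_i)$ and $z_i=\pi_\omega(\ell_i)$. By \eqref{exact},
\begin{equation}\label{copies}
H(\ell_1\mid\omega,\ell,V)=M,\qquad H(\ell_2\mid\omega,\ell,V,\ell_1)=M+1.
\end{equation}
The pair $(\ell_2,\omega)$ has the same law as $(\ell,\omega)$, so the corresponding entropies agree, and they continue to agree after refinement.

For fixed $\eps>0$, Lemma \ref{rescale} shows that $|a_1-a|\le\delta^\eps$ with probability $\lessapprox\delta^{\sigma\eps}$. On a fiber of $W$, the point $z$ stays near a line, and each value of $[z]$ has conditional probability $\approx\delta$. So $|z_2-z|\le\delta^\eps$ with probability $\lessapprox\delta^\eps$. After a refinement, we may therefore assume that
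$$|a_1-a|\gtrapprox1,\qquad|z_2-z|\gtrapprox1.$$

Let $\Pi\subset\RR^d$ be the hyperplane through $z$ normal to $a_1-a$. It is a function of $(\omega,\ell,\ell_1)$. By \eqref{slab}, $z_2-z$ is nearly parallel to $e$, while $a_1-a$ and $a_2-a$ are nearly orthogonal to $e$. Thus
\begin{equation}\label{null}
\operatorname{dist}(z_2,\Pi)\lessapprox\delta,\qquad|(a_2-a)\cdot(z_2-z)|\lessapprox\delta.
\end{equation}
After a further refinement, all the hyperplanes $\Pi$ are graphs over the same coordinate hyperplane, with bounded coefficients. Let $[\Pi]_w$ denote the rounding of the vector of coefficients.

The key point is that $\ell_1$ carries no information about $V$. Since $[z_1]=[z]$, we have $H(\ell_1\mid\omega,\ell)\le M$. The chain rule and \eqref{copies} give
$$H(V\mid\omega,\ell,\ell_1)=H(V\mid\omega,\ell)+H(\ell_1\mid\omega,\ell,V)-H(\ell_1\mid\omega,\ell)\ge2(d-2).$$
On the other hand, $V$ contains the direction of $z_2-z$ up to an error $\lessapprox\delta$. The $2$-planes containing a given direction form a family of dimension $d-2$, so $H(V\mid\omega,\ell,\ell_1,\ell_2)\le d-2$. Using \eqref{copies} again,
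$$H(\ell_2\mid\omega,\ell,\ell_1)\ge2(d-2)+(M+1)-(d-2)=M+d-1.$$
But \eqref{null} gives $H([z_2]\mid\omega,[\Pi])\le d-1$, and $H(\ell_2\mid\omega,[z_2])=M$. Hence
$$M+d-1\le H(\ell_2\mid\omega,[\Pi],\ell)\le H(\ell_2\mid\omega,[\Pi])\le H([z_2]\mid\omega,[\Pi])+M\le M+d-1.$$
So equality holds throughout:
\begin{equation}\label{full}
H(\ell_2\mid\omega,[\Pi],\ell)=H(\ell_2\mid\omega,[\Pi])=M+d-1,\qquad H([z_2]\mid\omega,[\Pi])=d-1.
\end{equation}
In other words, the points $z_2$ fill up the hyperplane $\Pi$. This recovers the missing factor $\delta^{-(d-2)}$. It remains to show that the points $\ell_2$ lie near a single null plane.

\subsection{The hyperplanes are essentially disjoint}
Put
$$h(w)=H([z]_w\mid\omega)=H([z_2]_w\mid\omega),\qquad p(w)=H([\Pi]_w\mid\omega).$$
Lemma \ref{rescale} with $c=0$, together with \eqref{null}, gives
\begin{equation}\label{hp}
h(1)-h(w)\le(d-\sigma)(1-w),\qquad h(w)\le p(w)+(d-1)w.
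\end{equation}
Let $q=H([\Pi]\mid\omega,[z_2])$, so that $\approx\delta^{-q}$ hyperplanes occur with each value of $(\omega,[z_2])$. By \eqref{full},
\begin{equation}\label{overlap}
q=p(1)+(d-1)-h(1).
\end{equation}
We claim that $q=0$.

Fix $\omega$ and $[\Pi]$. Choose uniformly a $\delta$-cube within distance $\lessapprox\delta$ of $\Pi$, in a fixed bounded region containing all the points $z_2$. A hyperplane whose coefficients differ from those of $\Pi$ by $\sim\delta^w$ passes within distance $\lessapprox\delta$ of this cube with probability $\lessapprox\delta^{1-w}$. At most $\lessapprox\delta^{-(p(1)-p(w))}$ such hyperplanes occur with $\omega$. By \eqref{full}, the values of $[z_2]$ make up a fraction $\gtrapprox1$ of the cubes. So Markov's inequality gives
$$q\le p(1)-p(w)-(1-w)$$
for some $w\in[0,1]$. Combining this with \eqref{overlap} and the second inequality in \eqref{hp}, we get
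$$h(1)\ge p(w)+d-w\ge h(w)+d(1-w).$$
Since $\sigma>0$, the first inequality in \eqref{hp} forces $w=1$. Hence $q=0$.

It follows that the original points $z$ also fill up $\Pi$. Indeed, by \eqref{overlap},
\begin{equation}\label{fill}
H([z]\mid\omega,[\Pi])\ge h(1)-p(1)=d-1.
\end{equation}

\subsection{A heavy null plane}
Fix $\omega$ and $[\Pi]$. Let $Y$ be the set of values of $\ell_2$ that occur with them. For each value of $[z]$ that occurs with them, choose one corresponding point $\ell$, and let $Y_0$ be the set of chosen points. By \eqref{full} and \eqref{fill},
$$|Y|\approx\delta^{-(M+d-1)},\qquad|Y_0|\approx\delta^{-(d-1)}.$$
The images of $Y$ and $Y_0$ under $\pi_\omega$ lie within distance $\lessapprox\delta$ of $\Pi$. Call a point of $Y_0$ and a point of $Y$ \emph{neighbors} if they occur together with our $\omega$ and $[\Pi]$. By \eqref{full}, each point of $Y_0$ has $\gtrapprox|Y|$ neighbors. Neighbors satisfy the second inequality in \eqref{null}.

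Choose $d$ points of $Y_0$ independently at random. By H\"older's inequality, the expected number of their common neighbors is $\gtrapprox|Y|$. For fixed $\eps>0$, the probability that the image of one of them lies within $\delta^\eps$ of the affine span of the images of the preceding ones is $\lessapprox\delta^\eps$. So we can choose points $(a^{(i)},z^{(i)})$, $0\le i\le d-1$, such that the $z^{(i)}$ span a simplex of $(d-1)$-dimensional volume $\gtrapprox1$, and the set $Y'$ of common neighbors has $|Y'|\gtrapprox|Y|$. Here and below we use $(a,z)$ as coordinates. Each value of $[z_2]$ accounts for $\lessapprox\delta^{-M}$ points of $Y$, so
\begin{equation}\label{cover}
|\pi_\omega(Y')|_\delta\gtrapprox\delta^{-(d-1)}.
\end{equation}

Translate so that $(a^{(0)},z^{(0)})=(0,0)$. Let $\xi$ be a unit normal to $\Pi$, and let a bar denote orthogonal projection to $\xi^\perp$. All the points under consideration have $|z\cdot\xi|\lessapprox\delta$. So every $(a,z)\in Y'$ satisfies
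$$|\bar a\cdot\bar z|\lessapprox\delta,\qquad|(\bar a-\bar a^{(i)})\cdot(\bar z-\bar z^{(i)})|\lessapprox\delta\quad(1\le i\le d-1).$$
Subtracting, we get the linear relations
$$|\bar a\cdot\bar z^{(i)}+\bar a^{(i)}\cdot\bar z-\bar a^{(i)}\cdot\bar z^{(i)}|\lessapprox\delta\quad(1\le i\le d-1).$$
The vectors $\bar z^{(i)}$ form a basis of $\xi^\perp$ with determinant $\gtrapprox1$, so we can solve for $\bar a$. There are a linear map $L$ of $\xi^\perp$ and a vector $v\in\xi^\perp$, both of norm $\lessapprox1$, such that
$$|\bar a-L\bar z-v|\lessapprox\delta\quad\text{on }Y'.$$

By \eqref{cover}, the quadratic polynomial $\bar z\cdot(L\bar z+v)$ is therefore $\lessapprox\delta$ on a subset of measure $\gtrapprox1$ of a fixed ball in $\xi^\perp$. By the Remez inequality, all its coefficients are $\lessapprox\delta$. So $|v|\lessapprox\delta$, and $L$ differs from its skew-symmetric part $L_0$ by $\lessapprox\delta$. Thus $Y'$ lies within distance $\lessapprox\delta$ of
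$$S=\{(a,z):z\cdot\xi=0,\ \bar a=L_0z\}.$$
This is a $d$-dimensional subspace on which $a\cdot z=0$, so it is a null plane. Now \eqref{wolff} gives
$$\delta^{-(M+d-1)}\lessapprox|Y'|\lessapprox\Lambda\delta^{-(d-1)}.$$
Hence $M\le\lambda$, which contradicts \eqref{Mlower}. We conclude that $\sigma=0$, and Theorem \ref{main} is proved. \qed

\section{Applications to rich motions and to Mattila's problem}

We first check that products obey the hypothesis of Theorem \ref{main}. Suppose that $\mu(B_R)\lesssim R^s$ and $\nu(B_R)\lesssim R^t$ for all balls of radius $R\ge\delta$. Let $S$ be the graph of a rigid motion, and let $\delta\le\rho\le R\le1$. In $N_\rho(S)$, each of $x$ and $y$ determines the other up to an error $O(\rho)$. Therefore
\begin{equation}\label{product}
(\mu\times\nu)(B_R\cap N_\rho(S))\lesssim\min(R^s\rho^t,R^t\rho^s)\le(\rho R)^{(s+t)/2}.
\end{equation}
Since $d\ge2$ and $\rho\le R$, we also have
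\begin{equation}\label{compare}
(\rho R/\delta^2)^{(s+t)/2}\le\max(\delta^{d-s-t},1)\,(\rho/\delta)(R/\delta)^{d-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{rich}]
Apply \eqref{product} and \eqref{compare} to the counting measures on $E_i$, multiplied by $\delta^{s_i}$. They show that $X=E_1\times E_2$ obeys \eqref{wolff} with $\Lambda\sim\max(\delta^{d-s_1-s_2},1)$. Apply Theorem \ref{main} with $\eps/2$.

For each $\theta$, let $Z_\theta$ be the set of $z$ such that the motion $(\theta,z)$ is $r$-rich. Let $X_\theta$ be the set of pairs $(x,y)\in X$ with $\operatorname{dist}(y-\theta x,Z_\theta)\le\delta$. Double counting gives
$$|Z_\theta|\lesssim r^{-1}\delta^d|X_\theta|,\qquad\big|\{y-\theta x:(x,y)\in X_\theta\}\big|_\delta\lesssim r^{-1}|X|.$$
The last quantity is less than $\delta^{\eps/2}\Lambda^{-1}|X|$ when $\delta$ is small. So $|X_\theta|<\delta^\eta|X|$ for all $\theta$ outside a set of measure $\lesssim\delta^\eta$. Integrating the first bound over $\theta$ and decreasing $\eta$ proves the theorem.
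\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
It suffices to prove the second statement, and we may replace $\theta$ by $-\theta$. By Frostman's lemma, there are compactly supported probability measures $\mu$ on $B$ and $\nu$ on $A$ with $\mu(B_R)\lesssim R^s$ and $\nu(B_R)\lesssim R^t$, where
$$\min(\dim A+\dim B,d)-\eps/2\le s+t\le d.$$
After translating and dilating, we may assume that both are supported in $[0,1)^d$. Put $\eps'=\eps/5$, and let $\eta$ be given by Theorem \ref{main} for $\eps'$.

Let $\delta$ be dyadic. For each dyadic $m\in[\delta^{3d},1]$, let $X_m$ be the set of corners of the dyadic $\delta$-cubes whose $\mu\times\nu$ measure lies in $(m/2,m]$. The remaining cubes have total measure at most $\delta^d$. By \eqref{product} and \eqref{compare}, $X_m$ obeys \eqref{wolff} with $\Lambda\sim\delta^{s+t}/m$. Let $\mathcal E_\delta$ be the union over $m$ of the exceptional sets from Theorem \ref{main}. It is covered by $\lesssim\delta^{\eta-D}\log(1/\delta)$ balls of radius $\delta$. Hence the set of $\theta$ that lie in infinitely many $\mathcal E_\delta$ has Hausdorff dimension at most $D-\eta$.

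Fix any other $\theta$, and let $\delta$ be small. Let $Z$ be a union of at most $\delta^{-(s+t)+2\eps'}$ cubes of side $\delta$. Let $X_m'\subset X_m$ correspond to the cubes that meet $\{(x,y):y-\theta x\in Z\}$. Either $|X_m'|<\delta^\eta|X_m|$, or Theorem \ref{main} gives
$$\delta^{-(s+t)+2\eps'}\gtrsim\delta^{\eps'}\delta^{-(s+t)}\,m|X_m|.$$
Since $m|X_m|\le2$, in both cases we get $m|X_m'|\lesssim\delta^\eta+\delta^{\eps'}$. Summing over $m$,
\begin{equation}\label{small}
(\mu\times\nu)\{(x,y):y-\theta x\in Z\}\lesssim(\delta^\eta+\delta^{\eps'})\log(1/\delta)+\delta^d.
\end{equation}

Suppose that $\dim(A-\theta B)<s+t-2\eps'$. Then for any $\delta_0>0$ we can cover $A-\theta B$ by dyadic cubes of sides $\delta\le\delta_0$, using at most $\delta^{-(s+t)+2\eps'}$ cubes of each side $\delta$. The preimages of these cubes have total measure at least $1$. But the sum of \eqref{small} over dyadic $\delta\le\delta_0$ tends to zero with $\delta_0$. This contradiction shows that
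$$\dim(A-\theta B)\ge s+t-2\eps'\ge\min(\dim A+\dim B,d)-\eps.\qedhere$$
\end{proof}

\noindent\emph{Remark.} Each step of Section 4 that forces an equality uses the power loss $\delta^\sigma$ with $\sigma>0$. The argument says nothing about a sum that is too small only by a constant factor at each of a sparse sequence of scales. This is why it gives full dimension and does not give positive measure.

\end{document}
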